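\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs,enumitem}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\mm}{\mathbf m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Failure of soliton resolution for damped NLKG]{Failure of soliton resolution for nonlinear damped Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
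\subjclass[2020]{35L71 (primary), 35B40, 35J61, 37K40}

\begin{abstract}
We study the equation
\[ \partial_{tt}u+2\alpha\partial_tu-\Delta u+u-f(u)=0\quad\text{on }[0,\infty)\times\RR^N,\qquad 2\le N\le5. \]
Given $\alpha>0$ and an energy subcritical $p>2$, we construct a nonlinearity $f$ for which soliton resolution is false. It is odd, satisfies the Ambrosetti-Rabinowitz condition, and differs from $|u|^{p-1}u$ by a smooth compactly supported function that vanishes on any prescribed bounded interval. The equation has a bounded finite energy solution which splits into solitons, one of which travels back and forth forever along an arc of pairwise non-congruent bound states. Hence the convergence theorem of Burq, Raugel and Schlag has no analogue without radial symmetry, and resolution along subsequences of times cannot be upgraded to all times.

The proof relies on a second result: the energy along a curve of positive radial profiles can be prescribed by the choice of $f$. In particular, the stationary equation can have a continuum of positive radial solutions.
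\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $\alpha>0$, $2\le N\le5$ and $2<p<p^*$, where $p^*=\frac{N+2}{N-2}$ ($p^*=\infty$ if $N=2$). This paper deals with
\begin{equation}\label{KG}
\partial_{tt}u+2\alpha\partial_tu-\Delta u+u-f(u)=0,\qquad x\in\RR^N,
\end{equation}
where $f$ is the power $f_*(u)=|u|^{p-1}u$ or a compactly supported perturbation of it. The Cauchy problem is locally well posed in $H^1\times L^2$, with an existence time that depends only on the norm of the data \cite[Theorem 2.3]{BRS}. With $F(u)=\int_0^uf$ and $\vec u=(u,\partial_tu)$, put
\[
\cS_f(v)=\int_{\RR^N}\Big\{\tfrac12|\nabla v|^2+\tfrac12v^2-F(v)\Big\}\dd x,\qquad E(\vec u)=\cS_f(u)+\tfrac12\|\partial_tu\|_{L^2}^2 .
\]
Then
\begin{equation}\label{diss}
\ddt E(\vec u)=-2\alpha\|\partial_tu\|_{L^2}^2 .
\end{equation}
A \emph{bound state} is a nonzero $H^1$ solution of $-\Delta q+q-f(q)=0$. We write $Q$ for the positive radial bound state of $f_*$, which is unique and non-degenerate \cite{K}.

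The central question on the long time dynamics of \eqref{KG} is whether every global solution approaches a sum of decoupled bound states. Under conditions on $N$ and on the nonlinearity, Feireisl \cite{F} and Li and Zhao \cite{LZ} proved this for bounded solutions along subsequences of times, with bound states that may depend on the subsequence. Convergence for all times is known in two general situations. Burq, Raugel and Schlag \cite{BRS} proved that every global radial solution converges to an equilibrium. Their theorem covers general odd subcritical nonlinearities with the Ambrosetti-Rabinowitz condition, and needs neither analyticity nor non-degeneracy. C\^ote, Martel and Yuan \cite{CMY} proved the resolution for $f_*$ in dimension one.

For $N\ge2$ without symmetry, the results concern special classes of solutions for $f_*$. C\^ote and Yuan \cite{CY} treated solutions with a single bound state, which is non-degenerate or has the simplest kind of degeneracy. Sums of two copies of $\pm Q$ were described by C\^ote, Martel, Yuan and Zhao \cite{CMYZ}. Larger sums were constructed by Feireisl \cite{F} and by C\^ote and Du \cite{CD}, and were classified or excluded in several cases by Ishizuka \cite{I1,I2,I3}.

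\subsection{Main results}
We show that, for the class of nonlinearities of \cite{BRS}, the answer is negative. This remains so if the solitons are allowed to rotate.

\begin{definition}\label{def:res}
A global solution of \eqref{KG} is \emph{resolved} if there are $L\ge0$, bound states $P_1,\dots,P_L$, points $x_l(t)\in\RR^N$ and matrices $O_l(t)\in O(N)$ such that, as $t\to\infty$, $|x_l(t)-x_{l'}(t)|\to\infty$ for $l\ne l'$ and
\[
\Big\|u(t)-\sum_{l=1}^LP_l\big(O_l(t)(\cdot-x_l(t))\big)\Big\|_{H^1}+\|\partial_tu(t)\|_{L^2}\to0 .
\]
\end{definition}

\begin{definition}
Let $M>0$. An odd function $f$ is \emph{$M$-admissible} if $f-f_*\in C_c^\infty(\RR)$, $f=f_*$ on $[-M,M]$, and $uf'(u)\ge2f(u)>0$ for all $u>0$.
\end{definition}

An admissible $f$ has the growth and the regularity of $f_*$; for instance it is $C^\infty$ when $p=3$. It satisfies the Ambrosetti-Rabinowitz condition $uf(u)\ge3F(u)$. So all its global radial solutions converge, by \cite[Theorem 1.2]{BRS}.

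\begin{theorem}\label{thm:1}
For every $M>0$ there exist an $M$-admissible $f$ and a global solution $\vec u$ of \eqref{KG}, bounded in $H^1\times L^2$, which is not resolved.

More precisely, there are signs $\sigma_j$, distinct points $\omega_j$ and curves $z_j(t)=(\omega_j+o(1))\log t$, for $0\le j<220$, with the following properties.
\begin{enumerate}
\item Every sequence $t_n\to\infty$ has a subsequence along which
\[
\Big\|u(t_n)-\sum_j\sigma_jP_j(\cdot-z_j(t_n))\Big\|_{H^1}+\|\partial_tu(t_n)\|_{L^2}\to0
\]
for some positive radial bound states $P_j$.
\item The profiles $P_1$ obtained in this way form a smooth arc, not reduced to a point.
\end{enumerate}
\end{theorem}

The nonlinearity comes from our second result. Let $K$ be the decaying fundamental solution of $-\Delta+1$. Let $X$ be the space of radial $C^2$ functions with finite norm $\sup(|v|+|\nabla v|+|\nabla^2v|)/\min(1,K)$. Let $I=[-1,3]$, and let $\mathscr D$ be the Fr\'echet space of smooth functions on $\RR$ supported in $I$. The bracket $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing.

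\begin{theorem}\label{thm:2}
Let $M,m>0$. There exist a radial $\psi\in C_c^\infty(\RR^N)$ and an open neighborhood $\mathscr U$ of $0$ in $\mathscr D$ with the following property. For each $W\in\mathscr U$ there are an $M$-admissible $f_W$ and positive functions $q_{W,a}\in X$, $a\in I$, such that
\begin{gather}
-\Delta q_{W,a}+q_{W,a}-f_W(q_{W,a})=W'(a)\psi,\label{qa}\\
\langle\partial_aq_{W,a},\psi\rangle=1,\qquad \cS_{f_W}(q_{W,a})=m+W(a).\label{qa2}
\end{gather}
The functions $f_W-f_*$ are supported in a fixed compact set, and the map $W\mapsto(f_W-f_*,q_{W,\cdot})$ is continuous from $\mathscr U$ to $C^\infty(\RR)\times C^\infty(I,X)$.
\end{theorem}

\subsection{Comments}
Theorem \ref{thm:1} does not decide the question for $f_*$ itself or for analytic $f$, and it says nothing against a resolution for generic data. It does show that $f_*$ is a limit, in $C^\infty_{\rm loc}$, of counterexamples. A proof for $f_*$ must therefore use more than the structural assumptions which suffice in the radial case. The phenomenon needs $N\ge2$, since on the line the bound state is unique up to sign and translation.

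On bounded domains, non-convergent solutions were constructed for heat equations by Pol\'a\v cik and Rybakowski \cite{PR} and Pol\'a\v cik and Simondon \cite{PS}, and for damped wave equations by Jendoubi and Pol\'a\v cik \cite{JP}. Their nonlinearities depend on $x$, and this freedom is used to realize a finite dimensional flow on an invariant manifold. Here only a function of one variable is available. For the harmonic map flow, Topping \cite{T} obtained non-unique bubbles by designing the target. Recently Chen, Holmer and Shen \cite{CHS} gave a counterexample to the resolution with fixed profiles for the undamped quintic wave equation in $\RR^3$. There, radiation moves one soliton inside its conformal class. Equation \eqref{KG} has neither conformal invariance nor persistent radiation, and our mechanism is different.

With $W=0$, Theorem \ref{thm:2} gives a continuum of positive radial bound states. Nonlinearities with at least three, or at least $k$, such states were found by D\'avila, del Pino and Guerra \cite{DPG} and by Cort\'azar, Garc\'ia-Huidobro and Herreros \cite{CGH}. As in \cite{DPG}, we use concentrated solutions of a nearly critical problem. To pass from an approximate family to an exact one, we apply the Nash-Moser theorem with the nonlinearity as the unknown. Choffrut and \v Sver\'ak \cite{CS} used that idea for steady Euler flows.

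Let us describe the proof of Theorem \ref{thm:1}. The solitons form an expanding framework, whose edges are repulsive or attractive according to the signs. The friction on a soliton is proportional to its energy, so the energies determine the stresses in the edges. A soliton with profile $q_{W,a}$ is pushed in the variable $a$ with a force of size $\pi/t$, where $\pi$ is the sum of the stresses on its edges. This force is not integrable in time. We design the framework so that $\pi=0$ at a distinguished vertex, whose soliton lies on an interval where $W=0$. Two other kinds of solitons lose their last small amounts of energy in steps, and they influence $\pi$ with opposite signs. If they take turns and wait long enough between the steps, the distinguished soliton crosses its interval infinitely often. We obtain such a $W$ from Baire's theorem. The modulation analysis adapts tools of \cite{CMYZ,CMY,CY}, and the unstable directions are handled by the topological argument of \cite{CMM}.

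Sections \ref{sec:2} and \ref{sec:3} deduce Theorem \ref{thm:1} from Theorem \ref{thm:2}. Section \ref{sec:4}, which is independent of them, proves Theorem \ref{thm:2}.

\section{Preliminaries}\label{sec:2}

\subsection{A balanced configuration}
We work in the plane $\RR^2\times\{0\}\subset\RR^N$. Set
\begin{gather*}
\vartheta=\frac\pi{22},\qquad \mathbf e_1=(1,0),\qquad \mathbf e=(\cos\vartheta,\sin\vartheta),\qquad \mathbf n=(\sin\vartheta,-\cos\vartheta),\\
\mathsf s=7\sin\vartheta<1,\qquad \mathsf c=\sqrt{1-\mathsf s^2},\qquad \mathbf v=\mathsf c\,\mathbf e-\mathsf s\,\mathbf n,\qquad r_i=\frac1{2\sin\vartheta}+i,\\
\omega_i=r_i\mathbf e_1\quad(0\le i\le7),\qquad \omega_8=\omega_7+\mathbf v,\\
\varkappa=-\mathbf v\cdot\mathbf e_1=\mathsf s\sin\vartheta-\mathsf c\cos\vartheta,\qquad \Lambda=2\varkappa\,(\omega_8\cdot\mathbf e)/\mathsf c .
\end{gather*}
Then $\omega_0\cdot\mathbf n=\omega_8\cdot\mathbf n=\frac12$. From $0.14231<\sin\vartheta<0.14232$ we get $\mathsf c<0.0875$, $0.055<\varkappa<0.143$, $3.513<r_0<3.514$ and $\omega_8\cdot\mathbf e>10.4$. Therefore
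\begin{equation}\label{lever}
2\Lambda>26>r_1+2r_7 .
\end{equation}

Let $s_1,s_2$ be the reflections of the plane across $\RR\mathbf e_1$ and $\RR\mathbf e$, and let $\Gamma=\langle s_1,s_2\rangle\times O(N-2)$. Since $s_1s_2$ has even order $22$, there is a homomorphism $\iota:\Gamma\to\{\pm1\}$, trivial on $s_1$ and on $O(N-2)$, with $\iota(s_2)=-1$. The orbits of $\omega_0,\dots,\omega_8$ contain $8\cdot22+44=220$ points $\omega_j$. If $\omega_j=\gamma\omega_i$ with $\gamma\in\Gamma$ and $i\le8$, we say that $j$ has \emph{type} $i$ and we put $\sigma_j=\iota(\gamma)\sigma_i$, where
\[ \sigma_0=\sigma_8=-1,\qquad\sigma_1=\dots=\sigma_7=1. \]

A function $v$ is \emph{symmetric} if $v\circ\gamma=\iota(\gamma)v$ for all $\gamma\in\Gamma$. The flow of \eqref{KG} preserves this property. A family of numbers indexed by $j$ is symmetric if it depends only on the type. A family of points $z=(z_j)$ is symmetric if $\omega_k=\gamma\omega_j$ implies $z_k=\gamma z_j$. Such families form a space $\mathcal Z$ of dimension $10$, with coordinates $z_0,\dots,z_7\in\RR\mathbf e_1$ and $z_8\in\RR^2$.

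The \emph{edges} of class $0,\dots,9$ are the images under $\Gamma$ of the pairs
\[ \{\omega_0,s_2\omega_0\},\quad\{\omega_0,\omega_1\},\ \dots,\ \{\omega_7,\omega_8\},\quad\{\omega_8,s_2\omega_8\}, \]
in this order. We write $j\sim k$ if $\{\omega_j,\omega_k\}$ is an edge, and $n_e$ for the number of edges of class $e$. For $z\in\mathcal Z$, let $\ell(z)\in\RR^{10}$ be the list of the edge lengths $|z_j-z_k|$. For $\tau\in\RR^{10}$, write $\tau_{jk}=\tau_e$ on edges of class $e$. Given symmetric masses $\mm=(m_j)$ with $m_j>0$, define $B_\mm:\RR^{10}\to\mathcal Z$ and the pressures $\pi_j$ by
\[
(B_\mm\tau)_j=\frac1{m_j}\sum_{k\sim j}\tau_{jk}(\omega_j-\omega_k),\qquad \pi_j(\tau)=\sum_{k\sim j}\tau_{jk}.
\]

\begin{lemma}\label{le:geo}
\begin{enumerate}
\item \emph{Distances.} If $j\sim k$ then $|\omega_j-\omega_k|=1$. All other pairs of distinct points satisfy $|\omega_j-\omega_k|>1$.
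\item \emph{Rigidity.} The maps $D\ell(\omega)$ and $B_\mm$ are invertible. The matrix $D\ell(\omega)B_\mm$ is symmetric and positive definite for $(\tau,\tau')=\sum_en_e\tau_e\tau'_e$.
\item \emph{Stresses.} The vector $\tau^\mm=B_\mm^{-1}\omega$ satisfies
\begin{equation}\label{pressure}
\pi_1(\tau^\mm)=m_1r_1+2\sum_{i=2}^7m_ir_i-2\Lambda m_8 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). The sector $\{|\arg x|<\vartheta\}$ contains $\omega_0,\dots,\omega_8$ and $s_1\omega_8$. These points are at distance at least $\frac12$ from its boundary, with equality only for the types $0$ and $8$. So points in different copies of the sector are at distance at least $1$, with equality only for edges of class $0$ or $9$. Inside the sector, $|\omega_8-\omega_{7-l}|^2=1+l^2-2l\varkappa>1$ for $l\ge1$, and $|\omega_8-s_1\omega_8|=2\sqrt{1-\varkappa^2}>1$.

Proof of (ii). Let $D\ell(\omega)z=0$. The classes $0,\dots,7$ give successively $z_0=\dots=z_7=0$. The classes $8$ and $9$ give $z_8\cdot\mathbf v=z_8\cdot\mathbf n=0$, so $z=0$. The other claims follow from the identity $\sum_jm_j(B_\mm\tau)_j\cdot z_j=(\tau,D\ell(\omega)z)$.

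Proof of (iii). The system $B_\mm\tau=\omega$ reads
\begin{equation}\label{balance}
\begin{gathered}
m_0r_0=\tau_0/r_0-\tau_1,\qquad m_ir_i=\tau_i-\tau_{i+1}\quad(1\le i\le6),\\
m_7r_7=\tau_7+2\varkappa\tau_8,\qquad m_8\,\omega_8\cdot\mathbf e=\mathsf c\,\tau_8,\qquad m_8/2=\tau_9-\mathsf s\,\tau_8 .
\end{gathered}
\end{equation}
Hence $\tau_2=\sum_{i=2}^7m_ir_i-\Lambda m_8$, and $\pi_1=\tau_1+\tau_2=m_1r_1+2\tau_2$.
\end{proof}

We call the indices of type $1$, $7$ and $8$ \emph{soft}. Thanks to \eqref{lever}, we can define $m>0$ by
\[ (2\Lambda-r_1-2r_7)\,m=2(r_2+\dots+r_6)\,\cS_{f_*}(Q). \]
Put $m_j^*=m$ for soft $j$ and $m_j^*=\cS_{f_*}(Q)$ otherwise, and let $\tau^*=\tau^{\mm^*}$. Then $\pi_1(\tau^*)=0$, so $\tau_1^*=-\tau_2^*=mr_1/2$. By \eqref{balance}, $\tau^*_0,\tau^*_1,\tau^*_8,\tau^*_9$ are positive and $\tau^*_2,\dots,\tau^*_7$ are negative. Also $\pi_7(\tau^*)=mr_7+2(1-\varkappa)\tau_8^*$. In summary,
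\begin{equation}\label{signs}
\sigma_j\sigma_k\tau^*_{jk}<0\ \ (j\sim k),\qquad \pi_1(\tau^*)=0,\qquad\pi_7(\tau^*)>0,\qquad\pi_8(\tau^*)>0 .
\end{equation}

Let $A=D\ell(\omega)B_{\mm^*}$ and $\mathcal M=-A\operatorname{diag}(\tau^*)$. Since $\ell$ is homogeneous of degree one, $A\tau^*=\mathbf 1:=(1,\dots,1)$. The matrix $\mathcal M$ is invertible, and it is symmetric for the scalar product $(A^{-1}\cdot,\cdot)$. We use the norm of this scalar product on $\RR^{10}$. We write $y=y^++y^-$ for the decomposition along the positive and negative spectral subspaces $E^\pm$ of $\mathcal M$.

\subsection{Spectral theory of the linearized operators}
We may assume $M>Q(0)$, so that $Q$ is a bound state for every $M$-admissible $f$. We apply Theorem \ref{thm:2} with the above $m$. In particular $f_0$ and $q_{0,a}$ correspond to $W=0$.

We have $q_{W,a}=K*(f_W(q_{W,a})+W'(a)\psi)$, and the source is $O(e^{-2|x|})$. So $q_{W,a}/K$ has a limit $g_W(a)$ at infinity, uniformly for $a\in I$ and $W$ near $0$, and
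\[
g_W(a)=\tilde g_W(a)+W'(a)\int\psi e^{x_1}\dd x,\qquad \tilde g_W(a):=\int f_W(q_{W,a})e^{x_1}\dd x>0 .
\]
Likewise $Q/K\to g_Q=\int Q^pe^{x_1}\dd x$. The Pohozaev identity gives
\begin{equation}\label{poho}
\|\partial_{x_1}q_{W,a}\|_{L^2}^2=m+W(a)+O(|W'(a)|),\qquad\|\partial_{x_1}Q\|_{L^2}^2=\cS_{f_*}(Q).
\end{equation}

\begin{lemma}\label{le:spec}
Let $a\in I$ and $\cL_a=-\Delta+1-f_0'(q_{0,a})$.
\begin{enumerate}
\item \emph{Spectrum.} The kernel of $\cL_a$ is spanned by $\partial_aq_{0,a}$ and the $\partial_{x_n}q_{0,a}$. The number of negative eigenvalues $-\lambda_l(a)^2$ does not depend on $a$. They are simple, and have radial normalized eigenfunctions $Y_l(a)\in H^2$ of class $C^1$ in $a$.
\item \emph{Coercivity.} There is $c>0$ such that, for $a\in I$ and $v\in H^1$,
\[
\langle\cL_av,v\rangle\ge c\|v\|_{H^1}^2-c^{-1}\Big(\langle v,\psi\rangle^2+|\langle v,\nabla q_{0,a}\rangle|^2+\sum_l\langle v,Y_l(a)\rangle^2\Big).
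\]
\item \emph{Tail.} $g_0'(a)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{GNN}, $\partial_rq_{0,a}<0$ for $r>0$. So $0$ is the lowest eigenvalue of $\cL_a$ on spherical harmonics of degree one, and $\cL_a$ is positive on those of higher degree. Radial eigenvalues are simple by uniqueness for the ODE. The function $\partial_aq_{0,a}$ is in the kernel by \eqref{qa}, and is nonzero by \eqref{qa2}. As the dimension of the kernel is constant, (i) follows from perturbation theory.

On the orthogonal complement of the $Y_l$, the quadratic form is nonnegative and vanishes only on the kernel. No nonzero element of the kernel is orthogonal to $\psi$ and $\nabla q_{0,a}$. The usual compactness argument then gives (ii).

Finally, the radial equation $\cL_av=0$ has one solution equivalent to $K$ at infinity, and one exponentially growing solution. So $\partial_aq_{0,a}$ is a nonzero multiple of the first, which is (iii).
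\end{proof}

Properties (i) and (ii) also hold for $Q$, without $\partial_aq_{0,a}$ and $\psi$. Replacing $(a,\psi)$ by $(2-a,-\psi)$ if necessary, we assume from now on that $g_0'<0$ on $I$.

\subsection{Modulation around the configuration}
We use a small parameter $\delta>0$ and a large initial time $T$, chosen in this order. We take $f=f_W$, with $W$ in the open set
\[
\mathscr U_\delta=\big\{W\in\mathscr U:\ \|W\|_{C^2}+\|f_W-f_0\|_{C^2}+\|q_{W,\cdot}-q_{0,\cdot}\|_{C^2(I,X)}<\delta^6\big\},
\]
and we often omit the index $W$. Implicit constants do not depend on $\delta$, $W$, $T$ or the solution. In this section, $o(1)$ denotes a quantity that tends to $0$ as $t\to\infty$, uniformly in $W$ and in the solution. We take $T$ so large that these quantities, as well as $t^{-1/2}$, are at most $\delta^6$ for $t\ge T$.

Let $z\in\mathcal Z$, and let $(a_j)$ be a symmetric family indexed by the soft $j$. For soft $j$ put
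\[
q_j=\sigma_jq_{W,a_j}(\cdot-z_j),\quad \psi_j=\sigma_j\psi(\cdot-z_j),\quad Y_{jl}=\sigma_jY_l(a_j)(\cdot-z_j),
\]
and $\phi_j=\partial_{a_j}q_j$, $g_j=g(a_j)$, $w_j=W'(a_j)$, $m_j=m+W(a_j)$, $\lambda_{jl}=\lambda_l(a_j)$. For the other $j$ we define $q_j,Y_{jl},\lambda_{jl}$ in the same way from $Q$, and put $g_j=g_Q$, $m_j=m_j^*$, $w_j=0$ and $\psi_j=\phi_j=0$. Let
\[
\cR=\sum_jq_j,\qquad G=f(\cR)-\sum_jf(q_j),\qquad\cL=-\Delta+1-f'(\cR).
\]
By \eqref{qa},
\begin{equation}\label{SR}
\cS'(\cR)=\sum_jw_j\psi_j-G .
\end{equation}
The reference values of the soft parameters are $a_1^*=0$, $a_7^*=1$ and $a_8^*=2$. Put $g_j^*=g_0(a_j^*)$ for soft $j$, and $g_j^*=g_Q$ otherwise. Define $\tau,y\in\RR^{10}$ by
\[
\tau_{jk}=-\sigma_j\sigma_k\frac{t}{2\alpha}g_jg_kK(z_j-z_k),\qquad |\tau^*_{jk}|\,e^{y_{jk}}=\frac t{2\alpha}g_j^*g_k^*K(z_j-z_k)\qquad(j\sim k).
\]

Consider a symmetric solution of \eqref{KG} on an interval starting at $T$. We say that it is \emph{in the tube} if $u=\cR+\varphi$, with continuous parameters $(z,a)$ such that
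\begin{gather}
\langle\varphi,\nabla q_j\rangle=0,\qquad\langle\varphi,\psi_j\rangle=0\qquad\text{for all }j,\label{orth}\\
\Big|\frac z{\log t}-\omega\Big|\le\delta,\qquad|y|\le\delta,\qquad|a_j-a_j^*|\le3\delta^2,\qquad\cN\le\delta^{5/2}.\label{boot}
\end{gather}
Here and below,
\[ \cN=\|\varphi\|_{H^1}+\|\partial_tu\|_{L^2},\qquad\cD=\cN^2+|w|^2 . \]
By \eqref{qa2} and the radial symmetry of the profiles, the Jacobian of \eqref{orth} with respect to $(z,a)$ is close to an invertible diagonal matrix. So the implicit function theorem applies. The decomposition is locally unique, preserves the symmetry, persists under small changes of $(u,W)$ and depends continuously on them. It is $C^1$ in time, with
\begin{equation}\label{rough}
|\dot z|+|\dot a|+\|\partial_t\varphi\|_{L^2}\lesssim\|\partial_tu\|_{L^2}.
\end{equation}
In the tube we have $\ell(z/\log t)=\mathbf 1+o(1)$. By Lemma \ref{le:geo} and \eqref{signs},
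\begin{equation}\label{shape}
z=(\omega+o(1))\log t,\qquad\tau_e=\tau_e^*(1+y_e)+O(\delta^2),
\end{equation}
and $K(z_j-z_k)=o(1)/t$ if $j\ne k$ are not adjacent. For the rest of this section the solution is in the tube.

\begin{lemma}[Interactions]\label{le:int}
Let $\xi$ be $\phi_j$ or a component of $-\nabla q_j$. Then
\begin{gather}
\|G\|_{L^2}+\|(f'(\cR)-f'(q_j))\xi\|_{L^2}\lesssim t^{-3/4},\label{int0}\\
-\langle G,\nabla q_j\rangle=\frac{2\alpha}t\Big(\sum_{k\sim j}\tau_{jk}(\omega_j-\omega_k)+O(|w_j|)+o(1)\Big),\label{int1}\\
\langle G,\phi_j\rangle=-\frac{2\alpha}t\Big(\frac{\tilde g'(a_j)}{g(a_j)}\pi_j(\tau)+o(1)\Big)\qquad(j\text{ soft}).\label{int2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\rho_k=|x-z_k|$ and $d=\min_{i\ne k}|z_i-z_k|=(1+o(1))\log t$. We have $|q_k|\lesssim e^{-\rho_k}$ and $|\xi|\lesssim e^{-\rho_j}$. Since $f$ is $C^2$ and $f(0)=0$, we also have $|G|\lesssim\sum_{i\ne k}|q_iq_k|$. For $i\ne k$, the function $e^{-\rho_i-\rho_k}$ is $O(t^{-3/4})$ in $L^1\cap L^2$. This gives \eqref{int0}.

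Let $G_j=G-f'(q_j)\sum_{k\ne j}q_k$. Where $z_j$ is the nearest center, $|G_j|\lesssim\sum_{k\ne j}e^{-2\rho_k}$, with $\rho_k\ge d/2$ and $\rho_j+\rho_k\ge d$. Elsewhere $|G_j|\lesssim e^{-d}$ and $\rho_j\ge d/2$. Thus $|G_j\xi|\lesssim\min(e^{-3d/2},e^{-\rho_j})$ everywhere, and $\langle G_j,\xi\rangle=o(1)/t$.

Let $k\ne j$ and $\mathbf u=(z_j-z_k)/|z_j-z_k|$. Locally uniformly in $x$,
\[ q_k(z_j+x)=\sigma_kg_kK(z_j-z_k)\big(e^{-x\cdot\mathbf u}+o(1)\big), \]
and everywhere $|q_k(z_j+x)|\lesssim K(z_j-z_k)e^{3|x|/2}$. As $|f'(q_j)\xi|\lesssim e^{-2\rho_j}$, we may insert this expansion in $\langle f'(q_j)\xi,q_k\rangle$. To conclude, use
\[
\int\nabla\big(f(q_{W,a})\big)e^{-x\cdot\mathbf u}\dd x=\tilde g(a)\mathbf u,\qquad\int\partial_a\big(f(q_{W,a})\big)e^{-x\cdot\mathbf u}\dd x=\tilde g'(a),
\]
the analogue of the first identity for $Q$, and $\tilde g=g+O(|W'|)$.
\end{proof}

In the next lemma, the error $\cD$ may be much larger than $1/t$ at some times. We will only use that it is integrable.

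\begin{lemma}[Equations of the parameters]\label{le:mod}
There are symmetric $C^1$ functions $\hat z,\hat a$, with $|\hat z-z|+|\hat a-a|\lesssim\cN$, such that
\begin{align}
\ddt\hat z&=\frac1t\big(B_{\mm(t)}\tau+o(1)\big)+O(\cD),\label{eqz}\\
\ddt\hat a_j&=-\beta(a_j)W'(a_j)+\frac1t\big(\gamma(a_j)\pi_j(\tau)+o(1)\big)+O(\cD).\label{eqa}
\end{align}
The functions $\beta=(2\alpha\|\partial_aq_{W,a}\|^2_{L^2})^{-1}$ and $\gamma=-2\alpha\beta\tilde g'/g$ are smooth and lie between two positive constants. Moreover $\hat z,\hat a$ and their time derivatives are continuous functions of $(\vec u,W)$.
\end{lemma}

\begin{proof}
Let $\mathsf p$ be $a_j$ or a component of $z_j$, and $\xi=\partial_{\mathsf p}q_j$. Put
\[ \hat{\mathsf p}=\mathsf p+\frac{\langle\partial_tu+2\alpha\varphi,\xi\rangle}{2\alpha\|\xi\|_{L^2}^2}. \]
Equation \eqref{KG} gives $\partial_t(\partial_tu+2\alpha\varphi)=-\cS'(u)-2\alpha\partial_t\cR$. Different derivatives of the same soliton are orthogonal, so $\langle\partial_t\cR,\xi\rangle=\dot{\mathsf p}\|\xi\|_{L^2}^2+O(t^{-3/4}\cN)$. With \eqref{rough} we obtain
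\[
2\alpha\|\xi\|_{L^2}^2\ddt\hat{\mathsf p}=-\langle\cS'(u),\xi\rangle+O(\cD+t^{-3/2}).
\]
Next,
\begin{equation}\label{taylor}
\cS'(u)=\cS'(\cR)+\cL\varphi+O(\varphi^2+|\varphi|^p).
\end{equation}
Differentiating \eqref{qa} and using \eqref{int0} gives $\cL\xi=\partial_{\mathsf p}(w_j\psi_j)+O_{L^2}(t^{-3/4})$. The product $\langle\varphi,\partial_{\mathsf p}(w_j\psi_j)\rangle$ vanishes by \eqref{orth} if $\mathsf p=a_j$, and it is $O(|w_j|\cN)$ otherwise. Hence, by \eqref{SR},
\begin{equation}\label{Sxi}
\langle\cS'(u),\xi\rangle=w_j\langle\psi_j,\xi\rangle-\langle G,\xi\rangle+O(\cD+t^{-3/2}).
\end{equation}
Here $\langle\psi_j,\phi_j\rangle=1$ for soft $j$, and $\langle\psi_j,\nabla q_j\rangle=0$. Now \eqref{eqz} and \eqref{eqa} follow from Lemma \ref{le:int}, \eqref{poho} and $|w|/t\le\cD+t^{-2}$. The lower bound on $\gamma$ holds because $\tilde g_W'$ is close to $g_0'<0$.
\end{proof}

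As in \cite{CMYZ,CY}, the exponential directions are measured by
\[
b_{jl}^\pm=\langle\partial_tu+\zeta_{jl}^\pm\varphi,Y_{jl}\rangle,\qquad\zeta^\pm_{jl}=\alpha\pm\sqrt{\alpha^2+\lambda_{jl}^2},\qquad\nu_{jl}^\pm=\zeta_{jl}^\pm-2\alpha .
\]
The numbers $\pm\nu^\pm_{jl}$ are bounded below by a positive constant.

\begin{lemma}[Exponential directions]\label{le:exp}
We have $|\dot b^\pm_{jl}-\nu^\pm_{jl}b^\pm_{jl}|\lesssim\delta^5$.
\end{lemma}

\begin{proof}
We drop the indices. By the choice of $\mathscr U_\delta$ and $T$, we have $\|\cL Y+\lambda^2Y\|_{L^2}\lesssim\delta^6$ and $|\langle\partial_t\cR,Y\rangle|\lesssim\delta^6$. From \eqref{SR} and \eqref{taylor},
\begin{equation}\label{SY}
\langle\cS'(u),Y\rangle=-\lambda^2\langle\varphi,Y\rangle+O\big(|w|+t^{-3/4}+\delta^6\cN+\cN^2\big).
\end{equation}
So, up to $O(\delta^5)$, the derivative of $\langle\varphi,Y\rangle$ is $\langle\partial_tu,Y\rangle$, and the derivative of $\langle\partial_tu,Y\rangle$ is $-2\alpha\langle\partial_tu,Y\rangle+\lambda^2\langle\varphi,Y\rangle$. It remains to use $\nu^\pm\zeta^\pm=\lambda^2$ and $|\dot\zeta^\pm|\lesssim\cN$.
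\end{proof}

\subsection{Energy estimates}
We write $E(t)=E(\vec u(t))$ and $|b|^2=|b^+|^2+|b^-|^2$.

\begin{lemma}\label{le:en}
\begin{enumerate}
\item \emph{Expansion.} There are $c,C>0$ such that
\begin{equation}\label{expan}
c\,\cN^2-C\big(|b|^2+t^{-3/4}\big)\le E(t)-\sum_jm_j(t)\le C\big(\cN^2+t^{-3/4}\big).
\end{equation}
\item \emph{Integrated bound.} For $T\le t_1\le t_2$,
\begin{equation}\label{intD}
\int_{t_1}^{t_2}\cD\dd t\lesssim E(t_1)-E(t_2)+\cD(t_1)+\cD(t_2)+t_1^{-1/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). Take a quadratic partition of unity that separates the centers, with gradients $O(1/\log t)$. Applying Lemma \ref{le:spec}(ii) near each center and using \eqref{orth}, we get
\begin{equation}\label{coer}
\langle\cL\varphi,\varphi\rangle\ge c\|\varphi\|_{H^1}^2-C\sum_{j,l}\langle\varphi,Y_{jl}\rangle^2 .
\end{equation}
Moreover $(\zeta^+_{jl}-\zeta^-_{jl})\langle\varphi,Y_{jl}\rangle=b_{jl}^+-b_{jl}^-$. By \eqref{qa2}, $\cS(\cR)=\sum m_j+O(t^{-3/4})$. By \eqref{SR} and \eqref{orth}, $\langle\cS'(\cR),\varphi\rangle=O(t^{-3/4}\cN)$. Taylor's formula now gives \eqref{expan}.

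Proof of (ii). For constants $C_1,C_2>0$, let
\[ \Theta=\varphi-C_1\sum_{j,l}\langle\varphi,Y_{jl}\rangle Y_{jl}+C_2\sum_jw_j\phi_j . \]
We have $\langle\cS'(u),\varphi\rangle=\langle\cL\varphi,\varphi\rangle+O(\cN^3+t^{-3/4}\cN)$. By \eqref{Sxi}, we also have $\langle\cS'(u),\phi_j\rangle=w_j+O(\cD+t^{-3/4})$. Combine these two identities with \eqref{SY} and \eqref{coer}. Choose $C_1$ to compensate the negative term in \eqref{coer}, and then $C_2$ to absorb the cross term $O(C_1|w|\|\varphi\|_{L^2})$. This gives
\[
\langle\cS'(u),\Theta\rangle\ge c\big(\|\varphi\|_{H^1}^2+|w|^2\big)-C\big(\delta\cD+t^{-3/4}\cD^{1/2}\big).
\]
On the other hand,
\[
\ddt\langle\partial_tu,\Theta\rangle=-\langle\cS'(u),\Theta\rangle-2\alpha\langle\partial_tu,\Theta\rangle+\langle\partial_tu,\partial_t\Theta\rangle,
\]
where $\|\Theta\|_{H^1}\lesssim\cD^{1/2}$ and $\|\partial_t\Theta\|_{L^2}\lesssim\|\partial_tu\|_{L^2}$ by \eqref{rough}. For small $\delta$ we deduce
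\[ c\,\cD\le-\ddt\langle\partial_tu,\Theta\rangle+C\big(\|\partial_tu\|_{L^2}^2+t^{-3/2}\big). \]
Integrate this inequality and use \eqref{diss}.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:3}

Let $h=\delta^2$. Fix a nonnegative $\overline W\in\mathscr U_\delta$ such that, for each $a^*\in\{0,1,2\}$,
\[
\overline W'<0\text{ on }[a^*-3h,a^*-h),\qquad\overline W=0\text{ on }[a^*-h,a^*],\qquad\overline W'>0\text{ on }(a^*,a^*+3h].
\]
A small multiple of any element of $\mathscr D$ with these signs will do. Let $\Omega=(1,1+h)\cup(2,2+h)$ and
\[
\mathscr W=\big\{W\in\mathscr U_\delta:\ W=\overline W\text{ outside }\Omega,\ \ W'\ge0\text{ on }\Omega\big\}.
\]
This is a nonempty open subset of a closed subset of $\mathscr D$, hence a Baire space. Its elements are nonnegative. The time $T$ may depend on $\overline W$, but it is the same for all $W\in\mathscr W$.

Let $\mathbb B$ be the set of pairs $\mathfrak s=(\mathfrak b,\mathfrak y)$, where $\mathfrak b=(\mathfrak b_{jl})$ is symmetric, $\mathfrak y\in E^+$, and $|\mathfrak s|:=\max(|\mathfrak b|,|\mathfrak y|)\le1$. For $W\in\mathscr W$ and $\mathfrak s\in\mathbb B$, let $\vec u_{W,\mathfrak s}$ be the solution with the following symmetric data at time $T$:
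\[ a_j=a_j^*,\qquad y=\tfrac14\delta\,\mathfrak y,\qquad\varphi=0,\qquad\partial_tu\in\operatorname{Span}(Y_{jl}),\qquad b^+=\delta^3\mathfrak b . \]
Here $y$ determines $z$ by Lemma \ref{le:geo}(ii). Also $b^+$ determines $\partial_tu$, because the $Y_{jl}$ are almost orthonormal. We say that $\vec u_{W,\mathfrak s}$ is \emph{trapped} if it exists and stays in the tube on $[T,\infty)$.

\begin{proposition}\label{prop:trap}
Let $\delta$ be small enough, and then $T$ large enough.
\begin{enumerate}
\item \emph{Existence.} Every $W\in\mathscr W$ has a trapped solution.
\item \emph{Compactness.} Let $W_n\to W$ in $\mathscr W$, and let $\vec u_n$ be trapped for $W_n$. Then a subsequence converges at each time, together with its parameters, to a trapped solution for $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider an interval $[T,T']$ on which $\vec u_{W,\mathfrak s}$ is in the tube and $|b^+|\le\delta^3$. Put $E_*=\sum_jm_j^*$.

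\emph{Step 1. Estimate on $\cN$.} At time $T$ we have $\cN+|b|\lesssim\delta^3$. Lemma \ref{le:exp} gives $|b^-|\lesssim\delta^3$ on $[T,T']$. By \eqref{diss} and \eqref{expan}, $E(t)\le E(T)\le E_*+C\delta^6$. Since $m_j\ge m_j^*$, the bounds \eqref{expan} and \eqref{intD} give
\begin{equation}\label{step1}
\cN\lesssim\delta^3,\qquad|E(t)-E_*|\lesssim\delta^6,\qquad\int_T^{T'}\cD\dd t\lesssim\delta^6 .
\end{equation}

\emph{Step 2. Estimate on $a$.} Suppose that $a_j-a_j^*\ge2h$ on $[t_1,t_2]$, with equality at $t_1$. On this interval, $W'(a_j)=\overline W'(a_j)$ is bounded below by a positive number that depends only on $\overline W$. For $T$ large, \eqref{eqa} gives $\ddt\hat a_j\le C\cD$ there. By \eqref{step1}, $a_j(t_2)-a_j^*\le2h+C\delta^3$. The lower bound is similar, so $|a_j-a_j^*|\le\frac52h$ on $[T,T']$.

\emph{Step 3. Estimate on $y$.} Define $\hat y$ like $y$, with $\hat z$ in place of $z$. Then $|\hat y-y|\lesssim\cN$. Use $K'/K\to-1$ at infinity, \eqref{eqz}, \eqref{shape} and $A\tau^*=\mathbf 1$. We find
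\[
\ddt\hat y=\frac1t\big(\mathbf 1-A\tau+O(\delta^6)\big)+O(\cD)=\frac1t\mathcal My+\mathcal E,\qquad|\mathcal E|\lesssim\frac{\delta^2}t+\cD .
\]
We remove the integrable part of the error by setting
\[
\tilde y(t)=y(T)+\hat y(t)-\hat y(T)-\int_T^t\frac{\cD(s)}{\cD(s)+\delta^2/s}\,\mathcal E(s)\dd s .
\]
This function and its derivative are continuous in $(t,\mathfrak s)$. By \eqref{step1},
\begin{equation}\label{eqy}
|\tilde y-y|\lesssim\delta^3,\qquad t\ddt\tilde y=\mathcal M\tilde y+O(\delta^2).
\end{equation}
Since $\tilde y^-(T)=0$, it follows that $|\tilde y^-|\lesssim\delta^2$.

\emph{Step 4. Choice of $\mathfrak s$.} Let $\Psi=(\delta^{-3}b^+,4\delta^{-1}\tilde y^+)$, so that $\Psi(T)=\mathfrak s$. As long as $|\Psi|\le1$, Steps 1--3 and \eqref{shape} show that all the inequalities in \eqref{boot} are strict. The solution then continues to exist and to stay in the tube. By Lemma \ref{le:exp} and \eqref{eqy}, if one of the two components of $\Psi$ has norm $1$, then this norm has a positive derivative.

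Suppose that no solution is trapped. Then the first time $T(\mathfrak s)$ at which $|\Psi|=1$ is finite. By transversality it is continuous in $\mathfrak s$, and it equals $T$ on $\partial\mathbb B$. So $\mathfrak s\mapsto\Psi(T(\mathfrak s))$ is a retraction of $\mathbb B$ onto $\partial\mathbb B$. This contradicts Brouwer's theorem and proves (i).

\emph{Step 5. Compactness.} Extract a subsequence such that $\mathfrak s_n\to\mathfrak s$. The solutions $\vec u_n$ are uniformly bounded in $H^1\times L^2$. They solve the equation with nonlinearity $f_W$ and source $(f_{W_n}-f_W)(u_n)$, which tends to $0$ in $L^\infty_tL^2_x$. By the estimates of the local Cauchy theory, $\vec u_{W,\mathfrak s}$ is global and is the limit of $\vec u_n$ on compact time intervals. The conditions \eqref{orth} and \eqref{boot} pass to the limit.
\end{proof}

We now fix $\delta$ and $T$. By \eqref{signs} and \eqref{shape}, we may assume that the coefficient of $1/t$ in \eqref{eqa} satisfies
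\begin{equation}\label{push}
\gamma(a_j)\pi_j(\tau)+o(1)\ge c>0\qquad\text{for }j=7,8\text{ and }t\ge T .
\end{equation}
For a $C^2$ function $\Xi$ we have $|\Xi'(\hat a_j)-\Xi'(a_j)|\lesssim\|\Xi\|_{C^2}\cN$. Hence \eqref{eqa} implies
\begin{equation}\label{chain}
\ddt\Xi(\hat a_j)=\Xi'(a_j)\Big[-\beta(a_j)W'(a_j)+\frac{\gamma(a_j)\pi_j(\tau)+o(1)}t\Big]+O\big(\|\Xi\|_{C^2}(\cD+t^{-2})\big).
\end{equation}

\begin{lemma}\label{le:asy}
Let $W\in\mathscr W$, and consider a trapped solution.
\begin{enumerate}
\item \emph{Convergence of the energies.} As $t\to\infty$, $\cD\to0$, each $W(a_j)$ has a limit $W_j^\infty$, and $E(t)\to E_*+\sum_{j\text{ soft}}W_j^\infty$. Moreover
\begin{equation}\label{budget}
\int_t^\infty(\cD+s^{-2})\dd s\lesssim\mathcal B(t):=E(t)-E_*+\cD(t)+t^{-1/2}.
\end{equation}
All cluster values of $a_1(t)$ lie in $[-h,0]$.
\item \emph{Drift.} Let $\Pi=2r_7W_7^\infty-2\Lambda W_8^\infty$. If $\Pi>0$, then $\limsup a_1(t)=0$. If $\Pi<0$, then $\liminf a_1(t)=-h$.
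\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). The energy is bounded and nonincreasing, so $\cD$ is integrable by \eqref{intD}. The functions $w$ and $b^\pm$ are Lipschitz and square integrable, hence they tend to $0$. By \eqref{rough}, $\ddt W(a_j)=O(\cD)$, so $W(a_j)$ converges. Therefore $E-\sum m_j$ converges. Its limit is $0$, by \eqref{expan} and $\liminf\cN=0$. Using \eqref{expan} again, $\cN\to0$. Since $\lim E\ge E_*$, \eqref{budget} follows from \eqref{intD}. Finally $W'(a_1)\to0$, and the critical set of $W$ in $[-3h,3h]$ is $[-h,0]$. In particular $W_1^\infty=0$.

Proof of (ii). Let $\mm^\infty=\lim\mm(t)$. Integrate \eqref{eqz} and compare with \eqref{shape}. This gives
\[ B_{\mm^\infty}\int_T^t\tau(s)\frac{\mathrm ds}s=\omega\log t+o(\log t). \]
By \eqref{pressure} and $\pi_1(\tau^*)=0$, we have $\pi_1(\tau^{\mm^\infty})=\Pi$. Hence
\[ \int_T^t\pi_1(\tau(s))\frac{\mathrm ds}s=\Pi\log t+o(\log t). \]
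Assume that $\Pi>0$ and $\limsup a_1<0$. Then $W'(a_1)\le0$ for large $t$. Integrating \eqref{chain} with $\Xi'=1/\gamma$ gives $\Xi(\hat a_1(t))\ge\Pi\log t-o(\log t)$. This is impossible, since $\hat a_1$ is bounded. The case $\Pi<0$ is the same with reversed signs.
\end{proof}

The next lemma shows that either sign of $\Pi$ can be imposed by an arbitrarily small change of $W$.

\begin{lemma}\label{le:dense}
The set of $W\in\mathscr W$ whose trapped solutions all satisfy $\Pi>0$ is dense in $\mathscr W$. The same holds for $\Pi<0$.
\end{lemma}

\begin{proof}
\emph{Step 1. Creating flat pieces.} Any element of $\mathscr W$ can be approximated by functions $W\in\mathscr W$ such that, for some $\eta\in(0,h/8)$ and for $a^*=1,2$,
\begin{equation}\label{flat}
W=0\text{ on }[a^*-h,a^*+4\eta],\qquad W'>0\text{ on }(a^*+4\eta,a^*+3h].
\end{equation}
Indeed, a convex combination with a small weight on $\overline W$ has a positive derivative on $\Omega$. Compose it with $a\mapsto a-4\eta\theta(a)$, where $\eta$ is small and $\theta\in C_c^\infty((1-h,1+h)\cup(2-h,2+h))$ equals $1$ near $1$ and $2$.

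Let $W$ satisfy \eqref{flat}, and consider a trapped solution. The function $W$ vanishes at its critical points in each interval $[a_j^*-3h,a_j^*+3h]$. So all the $W_j^\infty$ are zero. Moreover, \eqref{eqa} and \eqref{push} exclude that $W'(a_7)\le0$ for all large $t$. Thus
\begin{equation}\label{flat2}
\mathcal B(t)\to0,\qquad\limsup a_7(t)\ge1+4\eta .
\end{equation}

\emph{Step 2. Raising one flat piece.} Take $\chi\in C_c^\infty((1,1+h))$, nondecreasing on $[1,1+\eta]$ and equal to $1$ on $[1+\eta,1+h/2]$. For small $\epsilon>0$, the function $W_\epsilon=W+\epsilon\chi$ belongs to $\mathscr W$. Its critical set in $[1+\eta,1+3h]$ is $[1+\eta,1+4\eta]$, where it equals $\epsilon$. Its trapped solutions still have $W_8^\infty=0$. We claim that, for small $\epsilon$, they all have $W_7^\infty=\epsilon$, and therefore $\Pi>0$.

If not, there are $\epsilon_n\to0$ and trapped solutions $\vec u_n$ for $W_{\epsilon_n}$ with $W_7^\infty\ne\epsilon_n$. By Proposition \ref{prop:trap}, we may assume that they converge to a trapped solution $\vec u$ for $W$. Take a smooth nondecreasing $\Xi$, equal to $0$ on $(-\infty,1+2\eta]$ and to $1$ on $[1+3\eta,\infty)$. Then $\Xi'W_{\epsilon_n}'=0$. By \eqref{push}, \eqref{chain} and \eqref{budget}, each $\vec u_n$ satisfies
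\[ \Xi(\hat a_7(t))\ge\Xi(\hat a_7(t_1))-C_\eta\,\mathcal B(t_1)\qquad\text{for }t\ge t_1\ge T, \]
with $C_\eta$ independent of $n$. By \eqref{flat2}, we can choose $t_1$ such that the right-hand side, computed for $\vec u$, exceeds $\frac12$. The same is then true for $\vec u_n$ when $n$ is large. So $\vec u_n$ satisfies $\liminf a_7\ge1+2\eta$. Since $W_{\epsilon_n}'(a_7)\to0$, we get $W_7^\infty=\epsilon_n$, a contradiction.

To obtain $\Pi<0$, exchange the roles of the types $7$ and $8$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:1}]
For an integer $n\ge T$, let $\mathscr O_n^+$ be the set of $W\in\mathscr W$ such that every trapped solution satisfies $a_1(t)>-1/n$ for some $t>n$. Define $\mathscr O_n^-$ in the same way, with the condition $a_1(t)<-h+1/n$. The complements of these sets are closed by Proposition \ref{prop:trap}(ii). The sets are dense by Lemmas \ref{le:asy} and \ref{le:dense}. By Baire's theorem, some $W$ belongs to all of them.

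Take $f=f_W$ and a trapped solution, which exists by Proposition \ref{prop:trap}(i). It is bounded in $H^1\times L^2$. Since $\cD\to0$, statement (i) of the theorem follows from \eqref{qa} and \eqref{shape}. The cluster set of the continuous function $a_1$ is an interval. It lies in $[-h,0]$ and contains $-h$ and $0$. So the profiles $P_1$ are exactly the $q_{W,a}$ with $a\in[-h,0]$. They are pairwise distinct by \eqref{qa2}, and this proves (ii).

Suppose that the solution were resolved. Then every nonzero weak limit of $u(t_n,\cdot+z_1(t_n))$, with $t_n\to\infty$, would be the image under an isometry of one of finitely many bound states. But all the $q_{W,a}$ with $a\in[-h,0]$ are such limits, and two distinct radial $H^1$ functions are never related by an isometry. So the solution is not resolved. A translation in time moves $T$ to $0$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:4}

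The notation in this section is independent of Sections \ref{sec:2} and \ref{sec:3}. Let $H_*(v)=e^v$ if $N=2$, and $H_*(v)=v^{p^*+1}/(p^*+1)$ for $v>0$ if $N\ge3$. The radial solution of $\Delta U+H_*'(U)=0$ with $U(0)=c$ is
\[
U_c(r)=c-2\log\Big(1+\frac{e^cr^2}8\Big)\quad\text{or}\quad U_c(r)=c\Big(1+\frac{c^{4/(N-2)}r^2}{N(N-2)}\Big)^{-\frac{N-2}2},
\]
respectively. We will fix a large radius $R$. For large $R$ and $c\in[1,5]$ we have $\partial_cU_c(R)<0$ and $U_c(R)<\frac12$, and even $U_c(R)<0$ if $N=2$. Let
\[ J_0=\{U_c(R):2\le c\le3\}. \]
Let $J$ be a compact interval with right endpoint $6$, whose interior contains $[U_5(R),5]$. If $N\ge3$ we take $J\subset(0,\infty)$. We write $S_R$ for the area of the sphere of radius $R$.

\subsection{An inverse problem in a ball}
Let $H$ be close to $H_*$ in $C^\infty(J)$ and let $b\in J_0$. There is a unique radial solution $V_{H,b}$ of $\Delta V+H'(V)=0$ in $\{|x|\le R\}$ with $V(R)=b$ and $V(0)\in[1,5]$. Put
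\[ e_H(b)=\int_{|x|<R}\Big\{\tfrac12|\nabla V_{H,b}|^2-H(V_{H,b})\Big\}\dd x . \]
Since $V_{H,b}$ is a critical point for fixed boundary values,
\begin{equation}\label{de}
e_H'(b)=S_RV_{H,b}'(R),\qquad(D_He_H\cdot G)(b)=-\int_{|x|<R}G(V_{H,b})\dd x .
\end{equation}

\begin{lemma}\label{le:NM}
There is a continuous map $\mathcal G$ from a neighborhood of $(H_*,0)$ in $C^\infty(J)\times C^\infty(J_0)$ to the space of smooth functions supported in $[1,5]$, such that $\mathcal G(H_*,0)=0$ and
\[ e_{H+\mathcal G(H,d)}=e_H+d . \]
\end{lemma}

We use the Nash-Moser theorem in the form given by Hamilton \cite[Theorems III.1.1.1 and III.1.1.3]{H}. \emph{Let $\mathcal P$ be a smooth tame map between tame Fr\'echet spaces. Assume that, near $x_0$, its derivative has a smooth tame family of inverses (respectively, right inverses). Then $\mathcal P$ has a smooth tame inverse (respectively, right inverse), defined near $\mathcal P(x_0)$ and mapping this point to $x_0$.}

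We also use the following facts from \cite[Part II]{H}. The spaces in Lemma \ref{le:NM} are tame. So are the spaces of smooth functions on a rectangle or a triangle, by Seeley extension. Products, compositions, integrals, Seeley extensions and the inversion of diffeomorphisms are smooth tame. If a smooth tame family of linear maps has a continuous tame family of inverses, then the latter is smooth tame.

\begin{proof}
\emph{Step 1. Volterra operators.} On a rectangle $[0,x_0]\times[y_0,y_1]$, consider
\[ \mathcal Vg(x,y)=x\int_0^1k(x,y,\theta)\,g(\theta x,y)\dd\nu(\theta), \]
where $k$ is smooth and $\nu$ is a fixed finite positive measure without atoms. If $|g|\le x^n$, then $|\mathcal Vg|\le\|k\|_{C^0}x^{n+1}\int\theta^n\dd\nu$, and $\int\theta^n\dd\nu\to0$. So $\mathcal V$ has spectral radius zero on $C^0$, and $(1+\mathcal V)^{-1}$ is bounded on $C^0$ uniformly for bounded $k$.

A derivative of order $n$ of $\mathcal Vg$ is the sum of two terms. The first is an operator of the same form, with kernel $\theta^ik$ for some $i\le n$, applied to the same derivative of $g$. The second involves only lower derivatives of $g$, and is bounded by $C\sum_{i=1}^n\|k\|_{C^i}\|g\|_{C^{n-i}}$. By this triangular structure, $1+\mathcal V$ is invertible on every $C^n$. Induction and interpolation give, for $k$ bounded in $C^0$,
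\[ \|(1+\mathcal V)^{-1}g\|_{C^n}\le C_n\big(\|g\|_{C^n}+\|k\|_{C^n}\|g\|_{C^0}\big). \]
Hence $(k,g)\mapsto(1+\mathcal V)^{-1}g$ is smooth tame.

\emph{Step 2. The direct problem.} Put $\rho=r^2$. The radial solution with central value $c$ is the function $V(\rho,c)$ on $[0,R^2]\times[1,5]$ that solves
\[
V(\rho,c)-c+\frac\rho4\int_0^1\!\!\int_0^1\theta_1^{N/2-1}H'\big(V(\theta_1\theta_2\rho,c)\big)\dd\theta_1\dd\theta_2=0 .
\]
The left-hand side is a smooth tame function of $(H,V)$. Its derivative in $V$ has the form $1+\mathcal V$. By Step 1 and the Nash-Moser theorem, $H\mapsto V$ is smooth tame near $H_*$. As $\partial_cV(R^2,c)<0$, the map $H\mapsto e_H$ is smooth tame as well.

\emph{Step 3. The linearized problem.} We have $\partial_\rho V<0$ on the closed rectangle, and $V(R^2,c)<1$. So the equation $V(\rho,c)=v$ defines a smooth function $\rho=\varrho(c,v)$ on the triangle $1\le v\le c\le5$. Moreover $\varrho=(c-v)\varrho_1$, with $\varrho_1$ smooth and positive. For $G$ supported in $[1,5]$,
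\[
\int_{|x|<R}G\big(V(|x|^2,c)\big)\dd x=\int_1^c(c-v)^{N/2-1}k_H(c,v)G(v)\dd v=:\mathcal AG(c).
\]
Here $k_H=\frac12S_1\varrho_1^{N/2-1}|\partial_v\varrho|$ is smooth and positive, and is a smooth tame function of $H$.

Let $\mathcal J$ be the operator $\mathcal A$ with $k_H$ replaced by $1$. It is injective, since $\mathcal J^2$ is a multiple of the $N$-fold primitive. By Fubini's theorem,
\begin{gather*}
\mathcal J\mathcal AG(c)=\int_1^c(c-v)^{N-1}\tilde k(c,v)G(v)\dd v,\\
\tilde k(c,v)=\int_0^1\big(\theta(1-\theta)\big)^{N/2-1}k_H\big(v+\theta(c-v),v\big)\dd\theta .
\end{gather*}
Hence $\partial_c^N\mathcal J\mathcal A=k_0(1+\mathcal V)$, where $k_0(c)=(N-1)!\,\tilde k(c,c)>0$ and $\mathcal V$ is as in Step 1, with $x=c-1$.

Let $d\in C^\infty(J_0)$. Extend it, by a fixed Seeley operator, to a function supported in $\{U_c(R):\frac32\le c\le4\}$. Put $\tilde d(c)=d(V(R^2,c))$; this function vanishes near $c=1$. On $[1,4]$ define
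\[ G=-(1+\mathcal V)^{-1}\big(k_0^{-1}\mathcal J\partial_c^N\tilde d\big). \]
Then $G$ vanishes near $1$ and $\partial_c^N\mathcal J(\mathcal AG+\tilde d)=0$. So $\mathcal AG=-\tilde d$ on $[1,4]$. Extend $G$, by a fixed Seeley operator, to a function supported in $[1,5]$. Since $V_{H,b}(0)<4$ for $b\in J_0$, \eqref{de} gives $D_He_H\cdot G=d$. The map $(H,d)\mapsto G$ is smooth tame.

\emph{Step 4. Conclusion.} The map $\mathcal P(H,G)=(H,e_{H+G}-e_H)$ has a triangular derivative. By Step 3, this derivative has a smooth tame family of right inverses near $(H_*,0)$. We take for $\mathcal G$ the second component of the right inverse of $\mathcal P$.
\end{proof}

\subsection{The exterior problem}
Let $\lambda>0$ be small, and let $\kappa$ vary in a compact subset of $(0,\infty)$. Put
\[
\begin{cases}\mu^2=\kappa\lambda^{2-N},\quad u_0=0&\text{if }N\ge3,\\
\mu^2=\kappa/K(\lambda R),\quad u_0=8\pi\mu K(\lambda R)&\text{if }N=2.\end{cases}
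\]
To a function $u$ we associate $V$ by $u(\lambda x)=u_0+\mu V(x)$. Take a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,M]$ and to $1$ on $[M+1,\infty)$. For $u>0$, set
\[
\bar f(u)=u^p+\chi(u)\,\mu\lambda^{-2}H_*'\Big(\frac{u-u_0}\mu\Big),\qquad\bar F(u)=\int_0^u\bar f .
\]
For small $\lambda$ we have $u\bar f'\ge p\bar f$. The equation $-\Delta u+u=\bar f(u)$ becomes $\Delta V+H_\lambda'(V)=0$, where
\[ H_\lambda(V)=\lambda^2\mu^{-2}\big(\bar F(u)-\tfrac12u^2\big),\qquad u=u_0+\mu V . \]
As $\lambda\to0$, $H_\lambda\to H_*$ in $C^\infty(J)$. For $N\ge3$ this follows from $p<p^*$. For $N=2$ it holds because $u_0$ and $1/\mu$ are of order $|\log\lambda|^{1/2}$. We write $\cS^{\rm ext}(u)$ for the integral defining $\cS_{\bar f}(u)$, restricted to $\{|x|>\lambda R\}$.

\begin{lemma}\label{le:ext}
Let $R$ be large enough, and then $\lambda$ small enough. For $b\in J_0$ there is a positive radial decaying solution $u_b$ of $-\Delta u+u=\bar f(u)$ on $\{|x|\ge\lambda R\}$, such that the associated function $V_b$ satisfies $V_b(R)=b$ and $V_b<1$. Moreover, $\kappa=\kappa(\lambda)$ can be chosen so that
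\[
d_\lambda(b):=\frac{m-\cS^{\rm ext}(u_b)}{\mu^2\lambda^{N-2}}-e_{H_\lambda}(b)\longrightarrow0\quad\text{in }C^\infty(J_0)\text{ as }\lambda\to0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1. A fixed point problem.} Let $Z(r)=K(\lambda r)/K(\lambda R)$ for $r\ge R$. We look for $u(\lambda r)=(u_0+\mu b)Z(r)+\mu v(r)$, where $v(R)=0$ and
\[ (-\Delta+\lambda^2)v=n:=n_1+n_2,\qquad n_1=\lambda^2\mu^{-1}u^p,\qquad n_2=\chi(u)H_*'(V). \]
We write this as $v=\mathcal Kn$, with the Dirichlet Green operator
\[
\mathcal Kn(r)=Z(r)\int_R^\infty s^{N-1}Z(s)n(s)\int_R^{\min(r,s)}\frac{\mathrm d\sigma}{\sigma^{N-1}Z(\sigma)^2}\dd s .
\]
The function $r^{N-2}K(r)$ is decreasing. Hence $Z(s)\le(\sigma/s)^{N-2}Z(\sigma)$ for $\sigma\le s$, and
\begin{equation}\label{green}
|\mathcal Kn|\le Z\int_R^\infty s\log\frac sR\,\frac{|n(s)|}{Z(s)}\dd s,\qquad(\mathcal Kn)'(R)=\int_R^\infty\Big(\frac sR\Big)^{N-1}Zn\dd s .
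\end{equation}
We use the norm $\sup|v|/\varpi$, where $\varpi=\frac12(\min J_0)Z$ if $N\ge3$ and $\varpi=\min(1,K(\lambda r))$ if $N=2$. On the unit ball, $u$ is positive and comparable to $(u_0+\mu b)Z$. Also $V\le\frac32b<1$ if $N\ge3$, and $V\le b+1<1$ if $N=2$.

\emph{Step 2. Estimates for $N\ge3$.} Here $b$ is comparable to $R^{2-N}$, so $n_2\le Cs^{-4}\varpi$. By \eqref{green}, $\mathcal Kn_2\le CR^{-2}\varpi$, with $C$ independent of $R$. Let $\theta=\frac12(N-2)(p-1)\in(0,2)$. The change of variable $r=\lambda s$ gives
\[
\int_R^\infty s\Big(1+\log\frac sR\Big)\frac{n_1}Z\dd s\le C_R\lambda^\theta\int_{\lambda R}^\infty r\Big(1+\log\frac r{\lambda R}\Big)K^{p-1}\dd r,
\]
and the right-hand side is $O(|\log\lambda|^2(\lambda^\theta+\lambda^{2-\theta}))$.

\emph{Step 3. Estimates for $N=2$.} Here $e^b$ is comparable to $R^{-4}$, and $Z\le\varpi$ for small $\lambda$. Where $\chi(u)\ne0$ we have $\lambda s\le1$, because $\mu\to0$. In this region $K(\lambda R)-K(\lambda s)=\frac1{2\pi}\log\frac sR+O(1)$. For small $\lambda$ it follows that
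\[ V\le b-\tfrac72\log\tfrac sR+C,\qquad 1/Z\le C\big(1+\log\tfrac sR\big). \]
So $n_2/Z\le CR^{-1}s^{-3}$, and again $\mathcal Kn_2\le CR^{-2}\varpi$. Next, $u\le C\mu K(\lambda s)$. By comparison with the Green operator of the whole plane,
\[ \mathcal Kn_1(r)\le C\mu^{p-1}(K*K^p)(\lambda r)\le C\mu^{p-1}\varpi(r),\qquad\int n_1\dd x\le C\mu^{p-1}. \]

\emph{Step 4. Solution and limit.} The quantities $\mu\varpi/u$ and $\mu Z/u$ are bounded, and so are the functions $u^k\chi^{(k)}(u)$. Hence the bounds of Steps 2 and 3 also hold for the derivative in $v$. They hold for all derivatives in $(b,v)$, with constants that may depend on $R$ but not on $\lambda$. We fix $R$ large. For small $\lambda$, the map $v\mapsto\mathcal Kn$ is then a $\frac12$-contraction from the unit ball to the ball of radius $\frac12$. Its fixed point $v_b$ is smooth in $b$ and continuous in $\kappa$. By \eqref{green}, the functions $b\mapsto V_b'(R)$ are bounded in every $C^k(J_0)$ as $\lambda\to0$.

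As $\lambda\to0$, $V_b-v_b$ converges to $V^0=b(R/r)^{N-2}$ if $N\ge3$, and to $V^0=b-4\log(r/R)$ if $N=2$. The weight $\varpi$ and the kernel of $\mathcal K$ have pointwise limits, which define $\varpi_0$ and $\mathcal K_0$. Also $\chi(u)\to1$ pointwise. By dominated convergence, every limit point $v$ of $v_b$ in $C^1_{\rm loc}$ satisfies
\[ |v|\le\varpi_0,\qquad v=\mathcal K_0H_*'(V^0+v). \]
This problem is still a contraction. If $U_c(R)=b$, the explicit formulas show that $|U_c-V^0|\le CR^{-2}\varpi_0$, so $U_c-V^0$ is its solution. Therefore $V_b\to U_c$ in $C^1_{\rm loc}$, uniformly in $b$ and $\kappa$. With the $C^k$ bounds, this gives
\begin{equation}\label{mismatch}
V_{H_\lambda,b}'(R)-V_b'(R)\to0\quad\text{in }C^\infty(J_0).
\end{equation}

\emph{Step 5. Choice of $\kappa$.} Let $\mathcal E(b)=\mu^2\lambda^{N-2}e_{H_\lambda}(b)+\cS^{\rm ext}(u_b)$. Integration by parts gives
\[
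\frac{\cS^{\rm ext}(u_b)}{\mu^2\lambda^{N-2}}=\frac12\Big(\frac{u_0}\mu+b\Big)^2S_R|Z'(R)|+\int_{|x|>R}\Big\{\tfrac12nv_b-\lambda^2\mu^{-2}\bar F(u)\Big\}\dd x .
\]
If $N\ge3$, we use $0\le\bar F\le u\bar f$, Step 2 and dominated convergence. They give
\[ \mathcal E(b)\to\kappa\int_{\RR^N}\big\{\tfrac12|\nabla U_c|^2-H_*(U_c)\big\}\dd x=\frac\kappa N\|\nabla U_1\|_{L^2}^2 . \]
If $N=2$, then $\lambda^2\mu^{-2}\bar F(u)\le\lambda^2\mu^{-2}u^{p+1}+n_2$, so the integral over $\{|x|>R\}$ is bounded by Step 3. Since $\mu\to0$ and $S_R|Z'(R)|\sim1/K(\lambda R)$, we get $\mathcal E(b)\to32\pi^2\kappa$.

In both cases, the intermediate value theorem provides $\kappa(\lambda)$, in a fixed compact subset of $(0,\infty)$, with $\mathcal E(\max J_0)=m$. Then $d_\lambda(\max J_0)=0$. By \eqref{de} and its exterior analogue, $d_\lambda'(b)=S_R\big(V_b'(R)-V_{H_\lambda,b}'(R)\big)$. We conclude by \eqref{mismatch}.
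\end{proof}

\subsection{End of the proof of Theorem \ref{thm:2}}
By Lemma \ref{le:ext}, for small $\lambda$ the pair $(H_\lambda,d_\lambda)$ is interior to the domain of $\mathcal G$, and $\mathcal G(H_\lambda,d_\lambda)\to0$. Recall that $p^*>2$, and that $u_0/\mu\to\infty$ if $N=2$. So we can fix $\lambda$ such that $u_0+\mu>M+1$ and such that $G=\mathcal G(H_\lambda,d_\lambda)$ satisfies
\begin{equation}\label{AR}
(V+u_0/\mu)(H_*+G)''(V)>2(H_*+G)'(V)>0\qquad\text{for }V\in[1,5].
\end{equation}
We modify $\bar f$ smoothly on $(u_0+6\mu,\infty)$ so that $\bar f(u)/u^2$ stays nondecreasing and equals $u^{p-2}$ for large $u$. This is possible because $p>2$.

On the sphere $|x|=\lambda R$ we have $\partial_bu_b=\mu$. So there is a radial $\psi\in C_c^\infty(\{|x|>\lambda R\})$, supported near this sphere, with $\langle\partial_bu_b,\psi\rangle>4/|J_0|$ for all $b\in J_0$. For a suitable constant $c_0$, the map $b\mapsto\langle u_b,\psi\rangle-c_0$ is then a diffeomorphism from $J_0$ onto an interval $I_0$ whose interior contains $I$.

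For small $|s|$, the same contraction gives solutions $u_{b,s}$ of
\[ -\Delta u+u-\bar f(u)=s\psi\quad\text{on }\{|x|\ge\lambda R\}, \]
with the same boundary value as $u_b$. They are positive, satisfy $V<1$, and are smooth in $(b,s)$ for the weighted norm. Let $W\in\mathscr D$ be small. The equation
\begin{equation}\label{defb}
\langle u_{b,W'(a)},\psi\rangle=a+c_0
\end{equation}
defines a diffeomorphism $b=b_W(a)$ from $I_0$ onto $J_0$. It depends continuously on $W$, and does not depend on $W$ outside $I$. Write $u^{\rm ext}_a=u_{b_W(a),W'(a)}$, and define $d^W\in C^\infty(J_0)$ by
\begin{equation}\label{defd}
\mu^2\lambda^{N-2}\big(e_{H_\lambda}+d^W\big)(b_W(a))+\cS^{\rm ext}(u_a^{\rm ext})=m+W(a).
\end{equation}
The map $W\mapsto d^W$ is continuous, and $d^0=d_\lambda$. So, for $W$ in a neighborhood $\mathscr U$ of $0$, the function $G_W=\mathcal G(H_\lambda,d^W)$ is defined and satisfies \eqref{AR}. Let $f_W$ be the odd function with
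\[ f_W(u)=\bar f(u)+\mu\lambda^{-2}G_W'\Big(\frac{u-u_0}\mu\Big)\qquad\text{for }u>0 . \]
By \eqref{AR}, it is $M$-admissible. With $H=H_\lambda+G_W$, set
\[
q_{W,a}(x)=\begin{cases}u_0+\mu V_{H,b_W(a)}(x/\lambda)&\text{if }|x|\le\lambda R,\\u_a^{\rm ext}(x)&\text{if }|x|\ge\lambda R.\end{cases}
\]
This function is positive and continuous. The exterior piece satisfies $V<1$, so it is not affected by $G_W$. Hence \eqref{qa} holds on both sides of the sphere. Since $e_H=e_{H_\lambda}+d^W$, the identities \eqref{qa2} follow from \eqref{defb} and \eqref{defd}.

It remains to match the normal derivatives. Let $V_a^{\rm ext}$ be the function associated with $u^{\rm ext}_a$. Differentiating \eqref{defd} in $a$ and using \eqref{de}, we find
\[
\mu^2\lambda^{N-2}S_R\Big(V_{H,b_W(a)}'(R)-(V_a^{\rm ext})'(R)\Big)b_W'(a)+W'(a)\langle\psi,\partial_au_a^{\rm ext}\rangle=W'(a).
\]
By \eqref{defb}, $\langle\psi,\partial_au_a^{\rm ext}\rangle=1$, so the two derivatives agree. Thus $q_{W,a}$ is a smooth solution of \eqref{qa} on $\RR^N$. Its smoothness in $a$ and its continuity in $W$ follow from the construction; the weighted bounds on the space derivatives follow from the equation. This proves Theorem \ref{thm:2}. \qed

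\end{document}
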